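# Optimal damping of oscillatory integral operators in higher dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of results

This paper determines how much decay a damping factor restores to a degenerate oscillatory integral operator. Let $n\ge2$ and let $S(x,y)$ be a smooth real function on $\mathbb R^n\times\mathbb R^n$. For $\lambda\ge2$ and a bounded, compactly supported amplitude $B$, put
$$T_\lambda[B]f(x)=\int e^{i\lambda S(x,y)}B(x,y)f(y)\,dy.\tag{1.1}$$
Operator norms are taken on $L^2$. Throughout, $a\in C_c^\infty(\mathbb R^{2n})$ and $h=\det(\partial_{x_i}\partial_{y_j}S)$.

Hörmander [Ho] proved that $\|T_\lambda[a]\|\le C\lambda^{-n/2}$ when $h$ has no zeros on the support of $a$. Sogge and Stein [SoSt2] showed that for an arbitrary phase, $T_\lambda[a|h|^\alpha]$ obeys the same bound once $\alpha\ge5n/2$. They had earlier [SoSt1] obtained the full decay $|\zeta|^{-n/2}$ for the Fourier transform of a hypersurface measure in $\mathbb R^{n+1}$ damped by the $2n$-th power of the Gaussian curvature. Finding the least such power is known as the Sogge–Stein problem.

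For analytic phases with $n=1$, Phong and Stein [PhSt2] showed that the answer is $1/2$. In higher dimensions, the sharp results we know of require further hypotheses. Comech [Com] treated operators of corank one under finite type conditions. In the scalar case, convex hypersurfaces were studied in [CoDiMaMu] and [LeOh], and analytic surfaces in $\mathbb R^3$ in [IkMu]. The power $1/2$ is known not to suffice in general; see [CoDiMaMu] and [Gre2].

We find the threshold in every dimension, with no assumption on the phase beyond smoothness. We also find the best decay exponent for every smaller amount of damping.

**Definition 1.1.** For $\alpha\ge0$ let
$$\beta(\alpha)=\min\Big\{n\alpha,\ \frac{1+(n-1)\alpha}{2},\ 1+\alpha,\ \frac n2\Big\},\qquad \alpha_n=\max\Big(1,\frac n2-1\Big).$$
Thus $\beta(\alpha)=n/2$ exactly when $\alpha\ge\alpha_n$.

**Theorem 1.1.** Let $\alpha>0$.

**a)** For every smooth $S$ and every $\epsilon>0$,
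$$\|T_\lambda[a|h|^\alpha]\|\le C\lambda^{-\beta(\alpha)+\epsilon}.$$

**b)** If $\alpha$ is not an even integer, $\beta(\alpha)$ cannot be replaced by a larger number, even for polynomial phases of the form $\phi(x-y)$.

**Theorem 1.2.**

**a)** If $S$ is smooth, and $\alpha>\alpha_n$ or $\alpha$ is a positive even integer, then $\|T_\lambda[a|h|^\alpha]\|\le C\lambda^{-n/2}$.

**b)** If $S$ is real-analytic, then $\|T_\lambda[ah]\|\le C\lambda^{-n/2}$.

**c)** If $S$ is a polynomial and $n\ne4$, the bound in a) also holds at $\alpha=\alpha_n$.

We do not decide the endpoint $\alpha=\alpha_n$ in the remaining cases, nor when the $\epsilon$ in Theorem 1.1a) can be removed for $\alpha<\alpha_n$.

**Corollary 1.3.** Let $\sigma$ be surface measure on a smooth hypersurface in $\mathbb R^{n+1}$, let $K$ be its Gaussian curvature, and let $\chi$ be a smooth cutoff. For $\alpha>0$, the Fourier transform of $|K|^\alpha\chi\,d\sigma$ is $O(|\zeta|^{-\beta(\alpha)+\epsilon})$. It is $O(|\zeta|^{-n/2})$ if $\alpha>\alpha_n$ or $\alpha$ is an even integer. These exponents are best possible in the class of all such hypersurfaces.

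One ingredient is a higher-dimensional form of the operator van der Corput lemma of [PhSt1] and [PhStSt].

**Theorem 1.4.** Let $\Phi$ be a real polynomial of degree at most $D$. Let $E\subset[0,1]^{2n}$ be a semialgebraic set of complexity at most $D$ on which $|\det\Phi_{xy}|\ge\mu\ge1$. Then the operator with kernel $e^{i\Phi}1_E$ has norm at most $C_{n,D,\epsilon}\,\mu^{-\frac1{n+1}+\epsilon}$. The exponent $\frac1{n+1}$ is best possible.

**Examples.**

These examples prove all the sharpness assertions. Take $S(x,y)=\phi(x-y)$ and $a(x,y)=\chi_0(x)a_0(x-y)$. Apply the operator to $e^{-i\xi\cdot y}$ times the indicator of a large ball. This gives, uniformly in $\xi$,
$$\Big|\int e^{i\lambda\phi(y)+i\xi\cdot y}|\det\phi''(y)|^\alpha a_0(y)\,dy\Big|\le C\|T_\lambda[a|h|^\alpha]\|.\tag{1.2}$$
Let $I(\lambda)$ be the integral in (1.2) with $\xi=0$. We use the standard asymptotic formula
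$$\int_0^\infty e^{i\lambda t}t^{s-1}b(t)\,dt\sim b(0)\Gamma(s)e^{i\pi s/2}\lambda^{-s},$$
valid for $s>0$ and $b\in C_c^\infty(\mathbb R)$ with $b(0)\ne0$.

**Example 1.** Let $\phi=|y|^{2m}$, and let $a_0$ be radial and equal to 1 near the origin. Then $\det\phi''=c|y|^{n(2m-2)}$, so $I(\lambda)$ has exact order $\lambda^{-(n+n\alpha(2m-2))/2m}$. The decay exponent is $n/2$ when $m=1$, and it tends to $n\alpha$ as $m\to\infty$.

**Example 2.** This example and the next are in the spirit of the counterexamples in [CoDiMaMu] and [Gre2]. Write $y=(y',y_n)$ and $u=y_n-|y'|^2$. Take $a_0=a_1(y')a_2(u)$, where $\int a_1=1$ and $a_2=1$ near 0. If $\phi=g(u)$, then
$$\det\phi''=(-2g'(u))^{n-1}g''(u).$$
For $g=u^2$ we find that $I(\lambda)$ has exact order $\lambda^{-(1+(n-1)\alpha)/2}$.

For Theorem 1.4, take $\Phi=\lambda u(x-y)^2$ and $E=\{1\le\Phi\le2\}\cap[0,1]^{2n}$. Then $\mu\approx\lambda^{(n+1)/2}$, and testing on constants shows that the norm is at least $c\lambda^{-1/2}$.

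**Example 3.** Let $g=u+u^3$. In the variable $t=g(u)$, the amplitude is $|t|^\alpha$ times a smooth function that does not vanish at 0. The leading term of $I(\lambda)$ is therefore $c\sin(\pi\alpha/2)\lambda^{-1-\alpha}$ with $c\ne0$.

## 2. Outline of method.

The plan comes from Greenblatt's paper [G] on maximal averages. There a Hessian determinant serves as a damping factor, and the integral is split according to whether the determinant exceeds a negative power of $\lambda$. Where it is large, a nondegenerate argument applies. Where it is small, any spare power of the determinant gains a power of $\lambda$. That gain pays for cutting the domain into small cubes and replacing the phase by a Taylor polynomial, after which the relevant functions have boundedly many intervals of monotonicity.

We follow this plan. The task is then to estimate sharply the part of (1.1) where $|h|\approx\kappa$, for polynomial $S$. We use three tools.

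The first is a wave packet argument at the scale $r=\lambda^{-1/2}$. Since $h$ is the Jacobian of both $y\mapsto S_x$ and $x\mapsto S_y$, one full power of $h$ compensates for the overlap of the packets. This gives the bound $\lambda^{-n/2}\kappa^{-1}$ wherever the damping factor is smooth at scale $r$.

The second is an operator version of the stationary set method of Basu, Guo, Zhang and Zorin-Kranich [BaGuZhZo]. Their method bounds a scalar oscillatory integral by the measure of a sublevel set. It does not apply directly to $\langle Tf,g\rangle$, because $f$ and $g$ are arbitrary. We apply it instead, one factor at a time, to the kernel of a high power of $T^*T$. This gives the bound $(\lambda^n\kappa)^{-1/(n+1)}$, up to $\lambda^\epsilon$.

The third is a decomposition near $\{h=0\}$ with separate scales in $x$ and $y$. It handles the roughness of $|h|^\alpha$, which is the source of the term $1+\alpha$ in $\beta(\alpha)$.

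We write $X\lesssim Y$ for $X\le CY$, and $X\lessapprox Y$ if $X\le C_\epsilon\lambda^\epsilon Y$ for every $\epsilon>0$. All amplitudes are supported in $Q\times Q$ for a fixed cube $Q$. We always set $r=\lambda^{-1/2}$.

We use the following facts from real geometry.

- The structure $\mathbb R_{an,\exp}$ is o-minimal [DrMaMa]. "Definable" refers to this structure.
- The integral of a bounded globally subanalytic function over a cube, in some of its variables, is a definable function of the others [ClMi, Theorem 1.3].
- Definable functions are $C^1$ off a closed null set. In a definable family, the number of connected components of a set is uniformly bounded, as is the number of intervals of monotonicity of a function of one variable [Dr].

## 3. Preliminary lemmas and the case of smooth damping factors.

Let $M_k(x,y)$ be the sum of the absolute values of the $k\times k$ minors of $S_{xy}$, with $M_0=1$. Differentiating the determinant row by row gives
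$$|\partial^\nu h|\lesssim\sum_{1\le l\le\min(|\nu|,n)}M_{n-l}\qquad(\nu\ne0).\tag{3.1}$$

**Lemma 3.1.** For $0\le k\le n$ and $\epsilon>0$, uniformly in $x\in Q$, $\xi\in\mathbb R^n$ and $\rho>0$,
$$\int_{\{y\in Q:\,|S_x(x,y)-\xi|\le\rho\}}M_k^{1+\epsilon}\,dy\lesssim\rho^k.$$
If $S$ is real-analytic one may take $\epsilon=0$. For polynomials the constant then depends only on the degree and on $Q$. The same statements hold with $x$ and $y$ interchanged.

**Proof.** The case $k=0$ is trivial. Otherwise fix a minor, and freeze the $n-k$ variables $y_j$ that do not occur in it. The minor is then the Jacobian $J$ of a map $F$ of $k$ variables, made up of $k$ components of $S_x$.

If $S$ is analytic, the equation $F=\xi'$ has boundedly many nondegenerate solutions by o-minimality. For polynomials this follows from Bézout's theorem. The area formula proves the lemma in these cases.

For smooth $S$, it suffices by dyadic summation to show that for small $\kappa$ there are $O(\kappa^{-\epsilon/2})$ solutions with $|J|\ge\kappa$. We use polynomial approximation in the manner of Yomdin [Y]. At such a solution $\|(F')^{-1}\|\lesssim\kappa^{-1}$, so these solutions are $c\kappa$-separated. Cover the domain by $O(\kappa^{-\epsilon/2})$ cubes of side $\kappa^{\epsilon/2k}$, assuming as we may that $\epsilon<1$. On the double of each cube, $F$ is within $C\kappa^3$ in $C^1$ of a polynomial map $\tilde F$ whose degree depends only on $\epsilon$ and $k$. By the contraction principle, each of our solutions in the cube lies within $C\kappa^2$ of a nondegenerate solution of $\tilde F=\xi'$. These solutions are distinct, and Bézout's theorem bounds their number. ∎

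**Lemma 3.2.** Let $0<w_1,w_2\le r$ and $B\in C^{2n+2}$. Suppose that
$$w_1^{|i|}w_2^{|j|}|\partial_x^i\partial_y^jB|\le G\qquad(|i|+|j|\le2n+2),$$
where $G$ is supported in $Q\times Q$. Then $\|T_\lambda[B]\|^2\lesssim R_1R_2$, where
$$R_1=\sup_{x,\xi}\int\frac{G(x,y)\,dy}{(1+\lambda w_1|S_x-\xi|)^{n+1}},\qquad R_2=\sup_{y,\eta}\int\frac{G(x,y)\,dx}{(1+\lambda w_2|S_y+\eta|)^{n+1}}.$$

**Proof.** We use a wave packet transform (compare [CorFe]). Fix a real $\phi_0\in C_c^\infty$ supported in the unit ball, with $\|\phi_0\|_2=1$. The map
$$V_wf(u,\xi)=w^{-n/2}\int f(x)\,\phi_0\Big(\frac{x-u}{w}\Big)e^{-i\lambda\xi\cdot x}\,dx$$
is an isometry into $L^2((\lambda/2\pi)^n\,du\,d\xi)$.

The kernel of $V_{w_1}T_\lambda[B]V_{w_2}^*$ at $(u,\xi;v,\eta)$ is an integral over the window $|x-u|\le w_1$, $|y-v|\le w_2$. Rescale this window to unit size. Since $\lambda w_iw_j\le1$, the function $\lambda S$ differs from its affine Taylor polynomial by a function with bounded derivatives. Integration by parts therefore bounds the kernel by
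$$C(w_1w_2)^{-n/2}\iint_{\rm window}\frac{G(x,y)\,dx\,dy}{(1+\lambda w_1|S_x-\xi|)^{n+1}(1+\lambda w_2|S_y+\eta|)^{n+1}}.$$
We may evaluate $S_x$ and $S_y$ here at $(x,y)$ rather than at $(u,v)$, because they vary by $O(r)$ on the window and $\lambda w_lr\le1$.

Integrating this bound against $\lambda^n\,dv\,d\eta$ gives at most $C(w_1/w_2)^{n/2}R_1$. Integrating against $\lambda^n\,du\,d\xi$ gives at most $C(w_2/w_1)^{n/2}R_2$. Now apply Schur's test. ∎

In estimating $R_1$ and $R_2$, we split the weight dyadically and use bounds on the sets $\{|S_x-\xi|\le\rho\}$ and $\{|S_y+\eta|\le\rho\}$. Those bounds grow at most like $\rho^n$, so the dyadic sums converge.

**Proof of Theorem 1.2b), and of Theorem 1.2a) for even $\alpha$.** Let $m=\sum_{k=0}^nr^{n-k}M_k$. By (3.1), $r^{|\nu|}|\partial^\nu h|\lesssim m$ for every $\nu$. Apply Lemma 3.2 with $w_1=w_2=r$. On $Q\times Q$, take $G=Cm$ when $B=ah$, and $G=Cm^2$ when $B=ah^\alpha$ with $\alpha$ even. Lemma 3.1, with $\epsilon=0$ or $\epsilon=1$ respectively, gives $R_1,R_2\lesssim r^n$. ∎

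**Lemma 3.8 below is not needed; the last preliminary we require is the following.**

**Lemma 3.3.** Let $g$ be a polynomial of degree at most $D$ on $\mathbb R^n$, let $i\ne0$ be a multiindex, and let $A\ge1$. The set where $\partial^ig\ne0$ and $|g|\le Aw^{|i|}|\partial^ig|$ meets each cube of side $\rho$ in measure at most $C_{n,D,A}\,w\rho^{n-1}$.

**Proof.** Pass from $g$ to $\partial^ig$ one derivative at a time. At each point of the set, some step $p\mapsto\partial_lp$ satisfies $\partial_lp\ne0$ and $|p|\le Aw|\partial_lp|$. On a line parallel to the $l$-th axis, such a point lies within $DAw$ of a complex root of the restriction of $p$. Apply Fubini's theorem. ∎

## 4. Stationary sets for operators and the proof of Theorem 1.4.

In this section $(\Phi,B)$ ranges over a fixed globally subanalytic family of real functions on $Q\times Q$. We assume that $\Phi$ is a polynomial of bounded degree and that $|B|\le1$. Let $E=\{B\ne0\}$, and suppose that
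$$|\det\Phi_{xy}|\ge\mu\ \text{ on }E,\qquad |\{x:(x,y)\in E\}|\le w\ \text{ for every }y.$$
Fix $0\le\vartheta<\frac{n-1}{2n}$ and put
$$\mathcal N=\mu^{-(1-\vartheta)/(n+1)}w^\vartheta.$$
Constants may depend on the family, but not on its member or on $\mu$ and $w$.

The first lemma is a variant of Gressman's sublevel inequalities [Gre1].

**Lemma 4.1.** Let $p(x)$ and $q(y)$ be measurable real functions, one of which belongs to a fixed definable family. Then the operator whose kernel is the indicator of
$$E'=\{(x,y)\in E:|\Phi(x,y)-p(x)-q(y)|\le1\}$$
has norm $O(\mathcal N)$.

**Proof.** We begin with a fact about random vectors. If $v_1,\dots,v_n$ are independent copies of a bounded random vector $v\in\mathbb R^n$ with density at most $L$, then
$$\mathbb E|\det(v_1,\dots,v_n)|\gtrsim L^{-1}.\tag{4.1}$$
Indeed, the zonoid $Z$ with support function $\mathbb E|\langle v,\cdot\rangle|$ has volume $\frac{2^n}{n!}\mathbb E|\det(v_1,\dots,v_n)|$; see [Sc, Section 5.3]. The claim is invariant under linear maps, so by John's theorem we may assume that $Z$ lies between the balls of radii 1 and $\sqrt n$. Then $\mathbb E|v|\le n^{3/2}$, which forces $L\gtrsim1$. Since $|Z|\gtrsim1$, (4.1) follows.

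Suppose that $p$ is the definable function. Given measurable $U,V\subset Q$, let $V_x=\{y\in V:(x,y)\in E'\}$. Consider
$$J=\int_Q\int_{V_x^n}\big|\det\big(\Phi_x(x,y_j)-\nabla p(x)\big)_{j=1}^n\big|\,dy_1\cdots dy_n\,dx.$$
For fixed $y_1,\dots,y_n$, the determinant is the Jacobian of $x\mapsto(\Phi(x,y_j)-p(x))_j$. Under this map each point has boundedly many nondegenerate preimages, and the relevant $x$ are sent into a cube of side 2. Hence $J\lesssim|V|^n$.

Now fix $x$ with $|V_x|>0$. The map $y\mapsto\Phi_x(x,y)-\nabla p(x)$ carries normalized measure on $V_x$ to a measure with density $O((\mu|V_x|)^{-1})$, by Bézout's theorem. So (4.1) gives $J\gtrsim\mu\int|V_x|^{n+1}dx$. By Hölder's inequality,
$$|E'\cap(U\times V)|\lesssim\mu^{-\frac1{n+1}}(|U||V|)^{\frac n{n+1}}.$$
By symmetry this also holds when $q$ is the definable function.

We also have $|E'\cap(U\times V)|\le w|V|$. A geometric mean of the two bounds gives $|E'\cap(U\times V)|\lesssim\mathcal N(|U||V|)^s$, where $s=n(1-\vartheta)/(n+1)>1/2$. For $f\ge0$ on $Q$, Chebyshev's inequality gives $\int_0^\infty|\{f>t\}|^s\,dt\lesssim\|f\|_2$. The layer cake formula completes the proof. ∎

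**Theorem 4.2.** The operator $T$ with kernel $e^{i\Phi}B$ satisfies $\|T\|\le C_m\mathcal N^{1-1/m}$ for every positive even integer $m$.

**Proof.** Let $e^{i\Phi_m}B_m$ denote the kernel of $T$ for odd $m$ and of $T^*$ for even $m$. Let $K_m(x,y)$ be the kernel of the alternating product $\cdots TT^*T$ with $m$ factors.

Fix $y$, which we regard as one more parameter of the family. Define
$$\sigma_1(x,t)=B(x,y)\,(1-|t-\Phi(x,y)|)_+$$
and, recursively,
$$\sigma_{m+1}(x,t)=\int_QB_{m+1}(x,z)\big[\sigma_m(z,t-\Phi_{m+1}(x,z))-\sigma_m(z,t-\Phi_{m+1}(x,z)-1)\big]\,dz.\tag{4.2}$$
Each $\sigma_m$ is Lipschitz and compactly supported in $t$. By induction,
$$\int e^{it}\sigma_m(x,t)\,dt=2(1-\cos1)(1-e^i)^{m-1}K_m(x,y).\tag{4.3}$$

Unwinding (4.2) exhibits $\sigma_m$ as an integral over $Q^{m-1}$ of a bounded globally subanalytic function. So $\sigma_m$ is definable jointly in $x$, $t$ and all parameters. In particular $\sigma_m(x,\cdot)$ has $O_m(1)$ intervals of monotonicity. Put
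$$u_m(x)=\max_t|\sigma_m(x,t)|,\qquad d\nu_x=|\partial_t\sigma_m(x,t)|\,dt.$$
Then $\nu_x(\mathbb R)\le C_mu_m(x)$. Integrating by parts in (4.3) gives
$$|K_m(x,y)|\le C_mu_m(x).\tag{4.4}$$

We next compare $u_{m+1}$ with $u_m$. Let $p(x)$ be the least $t$ at which $|\sigma_{m+1}(x,t)|$ is maximal, with $p(x)=0$ if $u_{m+1}(x)=0$. The functions $p$ form a definable family. By (4.2),
$$u_{m+1}(x)\le\int_Q|B_{m+1}(x,z)|\;\nu_z\big(\{t:|p(x)-\Phi_{m+1}(x,z)-t|\le1\}\big)\,dz.$$
Write $\nu_z=\nu_z(\mathbb R)\int_0^1\delta_{q_\theta(z)}\,d\theta$, where $q_\theta(z)$ is the $\theta$-quantile of $\nu_z$ (and is 0 if $\nu_z=0$). Then
$$u_{m+1}(x)\le C_m\int_0^1\!\!\int_Q|B_{m+1}(x,z)|\,1_{\{|p(x)-\Phi_{m+1}(x,z)-q_\theta(z)|\le1\}}\,u_m(z)\,dz\,d\theta.$$
For each $\theta$, the inner operator is dominated by an operator of Lemma 4.1 or by its adjoint. Minkowski's inequality gives $\|u_{m+1}\|_2\le C_m\mathcal N\|u_m\|_2$.

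Since $u_1\le1$, (4.4) now yields $\|K_m(\cdot,y)\|_2\le C_m\mathcal N^{m-1}$ uniformly in $y$. For even $m$ we conclude that
$$\|T\|^m=\|(T^*T)^{m/2}\|\le\|K_m\|_{L^2(Q\times Q)}\le C_m\mathcal N^{m-1}.\qquad∎$$

The estimate of Theorem 1.4 is the case $B=1_E$, $\vartheta=0$. Its sharpness was shown in Example 2.

## 5. The dyadic estimate and the proofs of Theorems 1.1 and 1.2.

Fix an even, piecewise polynomial function $\psi\in C^{2n+2}(\mathbb R)$ that equals 1 on $[-1,1]$ and is supported in $[-2,2]$. Let $\omega(t)=|t|^\alpha(\psi(t)-\psi(2t))$. Then
$$|h|^\alpha=\sum_\kappa\kappa^\alpha\,\omega(h/\kappa),$$
where on $Q\times Q$ only dyadic $\kappa\lesssim1$ occur.

**Theorem 5.1.** Let $S$ be smooth, and fix $\gamma\ge0$ and $A>0$. For $\lambda^{-A}\le\kappa\lesssim1$,
$$\kappa^\gamma\,\|T_\lambda[a\,\omega(h/\kappa)]\|\lessapprox\lambda^{-\beta(\gamma)}.$$

**Proof.** *Reduction to polynomials.* Split $a$ into $O(\lambda^{2n\epsilon})$ smooth bumps on cubes of side $\lambda^{-\epsilon}$. On each cube, replace $S$ by a Taylor polynomial and $h$ by the corresponding determinant. If the degree is large enough in terms of $\epsilon$ and $A$, the kernel changes by $O(\lambda^{-2n})$.

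Let $\varphi\in C^{2n+2}$ be a fixed piecewise polynomial cutoff that equals 1 on the support of $a$. The Fourier transform of each bump has $L^1$ norm $O(1)$, and multiplying a kernel by a character does not change the operator norm. So each bump may be replaced by $\varphi$.

It therefore suffices to prove the estimate with $a=\varphi$, uniformly over polynomials $S$ of bounded degree with bounded coefficients. We may assume $h\not\equiv0$.

*The decomposition.* For $w=(w_1,w_2)$ with $w_l\in\{r,r/2,r/4,\dots\}$, let
$$\chi_{w_1,w_2}=\prod_{(i,j)\ne(0,0)}\psi\Big(\frac{w_1^{|i|}w_2^{|j|}\partial_x^i\partial_y^jh}{h}\Big).$$
This is a finite product. It vanishes near $\{h=0\}$, and we extend it there by zero. Set $\chi_{w_1,w_2}=0$ if either index equals $2r$, and define
$$\eta_w=\chi_{w_1,w_2}-\chi_{2w_1,w_2}-\chi_{w_1,2w_2}+\chi_{2w_1,2w_2}.$$
By telescoping, $\sum_w\eta_w=1$ where $h\ne0$. Let $E_w$ be the support of $\varphi\eta_w$. On $E_w$,
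$$w_1^{|i|}w_2^{|j|}|\partial_x^i\partial_y^jh|\le2|h|\quad\text{for all }i,j.\tag{5.1}$$
Consequently $\eta_w$ and $\omega(h/\kappa)$ have bounded derivatives on $E_w$, up to order $2n+2$, after rescaling by $(w_1,w_2)$.

Suppose that $w_1<r$. At each point of $E_w$ there are then $i\ne0$ and $j$ with
$$|h|\le(2w_1)^{|i|}(2w_2)^{|j|}|\partial_x^i\partial_y^jh|,\tag{5.2}$$
since otherwise the four terms of $\eta_w$ cancel in pairs nearby. By (5.1) and (5.2), Lemma 3.3 applies to $g=\partial_y^jh(\cdot,y)$. So for every $y$ and every cube $Q'$ of side $\rho$,
$$|\{x\in Q':(x,y)\in E_w\}|\lesssim w_1\rho^{n-1}.\tag{5.3}$$
Put $m_\rho=\sum_{k=0}^{n-1}\rho^{n-1-k}M_k$. By (5.2) and (3.1),
$$|h|\lesssim w_1m_r\lesssim w_1\quad\text{on }E_w.\tag{5.4}$$
For $\rho\ge r$, (5.4) and Lemma 3.1 give
$$\int_{|S_x-\xi|\le\rho}|h|1_{E_w}\,dy\lesssim w_1\min(1,\rho)^{n-1}.\tag{5.5}$$
We also have
$$\int_{|S_y+\eta|\le\rho}|h|1_{E_w}\,dx\lesssim w_1^2\min(1,\rho)^{n-2}.\tag{5.6}$$
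For $\rho\ge1$, this is immediate from (5.3) and (5.4). For $r\le\rho\le1$, note that $m_r\le m_\rho$. Also $m_\rho$ varies by a bounded factor on each cube of side $\rho$, because $S_{xy}$ changes by $O(\rho)$ there. Cover the domain of integration by such cubes. By (5.3) and (5.4), the left side of (5.6) is at most
$$Cw_1\frac{w_1}{\rho}\int_{|S_y+\eta|\le C\rho}m_\rho\,dx,$$
and Lemma 3.1 on a slightly larger cube proves (5.6).

The symmetric statements hold when $w_2<r$. Let $\Gamma_w=(R_1R_2)^{1/2}$ be the quantity in Lemma 3.2 for $G=|h|1_{E_w}$, and let $\rho_l=\min(1,(\lambda w_l)^{-1})$. Lemma 3.1, (5.5) and (5.6) show that
$$\Gamma_w\lesssim\begin{cases}r^n,&w_1=w_2=r,\\ w_1w_2(\rho_1\rho_2)^{(n-2)/2},&w_1,w_2<r,\\ w_1^{3/2}\,r^{(n-2)/2}\rho_1^{(n-1)/2},&w_1<r=w_2.\end{cases}\tag{5.7}$$
The case $w_2<r=w_1$ is symmetric to the last one, and we omit it from now on.

*Estimates for the pieces.* Let $N=\|T_\lambda[\varphi\,\eta_w\,\omega(h/\kappa)]\|$. By (5.4), only $O(\log^2\lambda)$ of these pieces are nonzero. So it is enough to show that $\kappa^\gamma N\lessapprox\lambda^{-\beta(\gamma)}$.

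Lemma 3.2 gives $\kappa N\lesssim\Gamma_w$. The phases $\lambda S$ and the amplitudes form a globally subanalytic family, because $|t|^\alpha$ enters only for $1/2\le|t|\le2$. Theorem 4.2 with $\vartheta=0$ and the trivial bound give
$$N\lessapprox\min\big(1,(\lambda^n\kappa)^{-1/(n+1)}\big).\tag{5.8}$$
For $\gamma\le1/(n+1)$ this yields $\kappa^\gamma N\lessapprox\lambda^{-n\gamma}$, as required.

Assume from now on that $\gamma>1/(n+1)$. Write $\ell(\gamma)=(1+(n-1)\gamma)/2$ and $v_l=\max(w_l,\lambda^{-1})$, so that $\rho_l=(\lambda v_l)^{-1}$.

*Case 1: $w_1=w_2=r$.* Here $\kappa N\lesssim\lambda^{-n/2}$, which suffices for $\gamma\ge1$. For $\gamma<1$, a geometric mean with (5.8) gives $\kappa^\gamma N\lessapprox\lambda^{-\ell(\gamma)}$.

*Case 2: $w_1,w_2<r$.* Let $W=(v_1v_2)^{1/2}$, so that $\lambda^{-1}\le W\le r$. Schur's test and (5.3) give $N\lesssim W$. By (5.4), $\kappa\lesssim W$. By (5.7), $\kappa N\lesssim W^2(\lambda W)^{2-n}$. Together these imply
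$$\kappa^\gamma N\lesssim W^{1+\gamma}(\lambda W)^{(2-n)\min(\gamma,1)}.$$
The right side is monotone in $W$. At $W=\lambda^{-1}$ it equals $\lambda^{-1-\gamma}$. At $W=r$ it is at most $\lambda^{-\min(\ell(\gamma),\,n/2)}$.

*Case 3: $w_1<r=w_2$.* Let $\tau=v_1/r$, so that $r\le\tau\le1$. By (5.7),
$$\kappa N\lesssim\lambda^{-n/2}\tau^{(4-n)/2}.\tag{5.9}$$

Suppose first that $\gamma\ge1$. For $n\le4$, (5.9) already suffices. For $n\ge5$, multiply it by $\kappa^{\gamma-1}\lesssim(r\tau)^{\gamma-1}$. The resulting bound is monotone in $\tau$. It is at most $\lambda^{-n/2}$ at $\tau=1$, and it equals $\lambda^{-\gamma-n/4}\le\lambda^{-1-\gamma}$ at $\tau=r$.

Now suppose that $\gamma<1$. Apply Theorem 4.2 again, this time using (5.3) and taking $\vartheta$ close to $(n-1)/2n$. We get
$$\kappa^{1/2n}N\lessapprox\lambda^{-1/2}v_1^{(n-1)/2n}=\lambda^{-\ell(1/2n)}\,\tau^{(n-1)/2n}.$$
A geometric mean with (5.9) gives
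$$\kappa^\gamma N\lessapprox\lambda^{-\ell(\gamma)}\tau^{e(\gamma)},$$
where $e$ is the affine function with $e(\frac1{2n})=\frac{n-1}{2n}$ and $e(1)=\frac{4-n}2$. This suffices whenever $e(\gamma)\ge0$, and in particular when $n\le4$.

For $n\ge5$, let $\gamma_0=1/(n-3)$. A computation gives
$$\Big(1-\frac1{2n}\Big)e(\gamma_0)=\frac{(n-4)(n-5)}{4n(n-3)}\ge0.$$
So $e(\gamma)<0$ only if $\gamma_0<\gamma<1$. The worst case is then $\tau=r$, where the decay exponent is $\ell(\gamma)+e(\gamma)/2$. This affine function is at least $\ell(\gamma_0)=1+\gamma_0$ at $\gamma_0$, and it equals $1+n/4\ge2$ at $\gamma=1$. It is therefore at least $1+\gamma$ in between. ∎

**The proofs of Theorems 1.1 and 1.2.**

Take $A=n/\alpha$. The terms with $\kappa<\lambda^{-A}$ contribute $O(\lambda^{-n})$ in total. There are $O(\log\lambda)$ other terms, and Theorem 5.1 with $\gamma=\alpha$ proves Theorem 1.1a). Part b) follows from Examples 1–3.

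Now let $\alpha>\alpha_n$. For $\lambda^{-A}\le\kappa\le r$, apply Theorem 5.1 with $\gamma=\alpha_n$. The spare factor $\kappa^{\alpha-\alpha_n}\le\lambda^{-(\alpha-\alpha_n)/2}$ absorbs the loss $\lambda^\epsilon$, so these terms sum to $O(\lambda^{-n/2})$.

For $\kappa>r$, the amplitude $a\,\omega(h/\kappa)$ has bounded derivatives at scale $r$. Lemma 3.2 applies with $w_1=w_2=r$ and $G=C(|h|/\kappa)^{1+\epsilon}$ on $Q\times Q$. By Lemma 3.1,
$$\kappa^\alpha\|T_\lambda[a\,\omega(h/\kappa)]\|\lesssim\kappa^{\alpha-1-\epsilon}\lambda^{-n/2}.$$
This is summable when $\epsilon<\alpha-1$, which completes the proof of Theorem 1.2a).

For Theorem 1.2c), let $S$ be a polynomial and $\alpha=\alpha_n$. As before we may replace $a$ by $\varphi$, but we do not decompose in $\kappa$. By (5.1) and Lemma 3.2,
$$\|T_\lambda[\varphi\,\eta_w|h|^\alpha]\|\lesssim\Gamma_w\sup_{E_w}|h|^{\alpha-1}.$$
We sum this in $w$, using (5.4) and (5.7). Case 1 contributes $O(r^n)$. Case 2 contributes at most a constant times
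$$\Big(\sum_{w_1<r}w_1^{(1+\alpha)/2}\rho_1^{(n-2)/2}\Big)^2.$$
Since $n\ne4$, we have $\alpha\ne n-3$, so the sum is geometric on each side of $w_1=\lambda^{-1}$. Its square is $O(\lambda^{-1-\alpha}+\lambda^{-n/2})=O(\lambda^{-n/2})$. Case 3 contributes at most a constant times
$$r^{(n-2)/2}\sum_{w_1<r}w_1^{\alpha+1/2}\rho_1^{(n-1)/2}.$$
This is $O(r^n)$ for $n\le3$. For $n\ge5$ it is $O(\lambda^{1-3n/4}\log\lambda)$, which is again $O(\lambda^{-n/2})$. ∎

**Proof of Corollary 1.3.** We may work near one point of the hypersurface. Given a unit frequency $\zeta_0$, choose a vector that is transversal to the tangent plane and not orthogonal to $\zeta_0$. In linear coordinates with this vector as the last axis, the surface is the graph of a function $\phi$. Moreover $K$ is $\det\phi''$ times a smooth nonvanishing function.

For $\zeta$ in a cone about $\zeta_0$, the Fourier transform or its conjugate is then the integral in (1.2), with $\lambda\approx|\zeta|$. Finitely many such cones cover all frequencies, so Theorems 1.1a) and 1.2a) give the stated bounds. The graphs in Examples 1–3 show that they are sharp. ∎
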